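\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Generic blow-up for the fractional heat equation]
{Generic blow-up for the fractional semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how nonnegative solutions of $u_t+(-\Delta)^{\alpha/2}u=u^p$ on $\R^n$ generically blow up, for every $n\geq1$, $0<\alpha<2$ and $p>1$.
For an open dense subset of the data which blow up, the solution has the ODE rate, attains this rate at exactly one point $a$, and has there the profile $((p-1)(T-t+Q(x-a)))^{-1/(p-1)}$ with a positive definite quadratic form $Q$.
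Its blow-up set is $\{a\}$ if $p>\frac{n+4}{n+2}$, and the whole space otherwise.
The main tool is an $\varepsilon$-regularity theorem for a scale invariant quantity which becomes monotone once it is small.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A nonlinear parabolic equation may have many kinds of singularities, and one wants to know which of them survive a perturbation of the initial datum.
We answer this question for nonnegative solutions of the semilinear heat equation with fractional diffusion.
For the usual Laplacian, the study of singularities rests on the monotonicity formula of Giga and Kohn \cite{GK1,GK2}.
No such formula is available for a general fractional Laplacian, and the known results on the blow-up rate and profile require restrictions on the exponent or on the solution.
We state our results first and return to the earlier work in Section \ref{sec:background}.

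\subsection{Basic notions}
Fix $n\geq1$, $0<\alpha<2$ and $p>1$, and put
\[
\Lambda:=(-\Delta)^{\alpha/2},\qquad \beta:=\frac1{p-1},\qquad \kappa:=\beta^\beta .
\]
Let $X$ be the set of nonnegative continuous functions on $\R^n$ which vanish at infinity, with the topology of uniform convergence.
For $u_0\in X$, the problem
\begin{equation}\label{eq}
u_t+\Lambda u=u^p,\qquad u(\,\cdot\,,0)=u_0
\end{equation}
has a unique mild solution $u\in C([0,T);X)$ with maximal existence time $T=T(u_0)$. We write
\[
\mathcal B:=\{\,u_0\in X\mid T(u_0)<\infty\,\},\qquad M(t):=\max_{\R^n}u(\,\cdot\,,t),\qquad \tau:=T-t .
\]
The function $\kappa\tau^{-\beta}$ is the solution of $y'=y^p$ which blows up at $T$.
The \emph{blow-up set} consists of the points $x$ such that $u$ is unbounded near $(x,T)$.

\subsection{Key definitions}
Since $\Lambda$ is nonlocal, a point may blow up only because it receives mass from a singularity located elsewhere.
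We therefore single out the points where the full rate is attained.

\begin{definition}
Let $u_0\in\mathcal B$. We say that $u$ is \emph{of ODE type} if $\tau^\beta M(t)\to\kappa$ as $t\to T$.
A point $a\in\R^n$ is a \emph{peak} if $\tau^\beta u(a,t)\to\kappa$.
\end{definition}

\begin{definition}
Let $Q$ be a nonnegative quadratic form on $\R^n$, identified with its symmetric matrix.
A peak $a$ has the \emph{quadratic profile} $Q$ if
\begin{equation}\label{profile}
\tau^\beta u(a+\sqrt\tau\,\xi,t)\longrightarrow\kappa\,(1+Q(\xi))^{-\beta}\qquad(t\to T)
\end{equation}
locally uniformly in $\xi\in\R^n$.
\end{definition}

\subsection{The main theorem}

\begin{theorem}\label{main}
There is a set $\mathcal G\subset\mathcal B$, open in $X$ and dense in $\mathcal B$, such that the following hold for every $u_0\in\mathcal G$.
\begin{itemize}
\item[(i)] The solution is of ODE type and has exactly one peak $a$. This peak has a positive definite quadratic profile $Q$. The triple $(T,a,Q)$ depends continuously on $u_0\in\mathcal G$.
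\item[(ii)] If $p>\frac{n+4}{n+2}$, then $u$ is bounded on $\{|x-a|\geq r\}\times[0,T)$ for every $r>0$, and
\begin{equation}\label{fullprofile}
u(x,t)=(1+o(1))\,\kappa\,\bigl(T-t+Q(x-a)\bigr)^{-\beta}\qquad\text{as }(x,t)\to(a,T).
\end{equation}
\item[(iii)] If $p\leq\frac{n+4}{n+2}$, then $u(x,t)\to\infty$ as $t\to T$ for every $x\in\R^n$.
\end{itemize}
\end{theorem}

No symmetry or monotonicity in time is assumed, and $p$ may be Sobolev critical or supercritical.
The picture differs from the one for $\alpha=2$ in three respects.
The profile has no logarithmic correction.
The form $Q$ is not universal: the forms which occur are dense among the positive definite ones (Corollary \ref{allQ}).
Finally, single point blow-up is generic only above the exponent $\frac{n+4}{n+2}$, which does not depend on $\alpha$.

For the rate and the existence of a profile, it is enough to vary the amplitude of the datum.

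\begin{theorem}\label{rays}
Let $u_0\in X$. For almost every $\lambda>0$ such that $\lambda u_0\in\mathcal B$, the solution with datum $\lambda u_0$ is of ODE type.
Its peaks form a nonempty compact set, each of them has a quadratic profile, and $\tau^\beta u(x,t)\to0$ at every other point $x$.
\end{theorem}

\subsection{The strategy of the proof}
There are three ingredients.
\begin{itemize}
\item[(i)] \emph{An $\varepsilon$-regularity theorem.}
Let $N(t)$ be the least number with $\nabla^2u(\,\cdot\,,t)\geq-N(t)I$, and put $\Theta:=(N/M)^{\alpha/2}M^{1-p}$.
This scale invariant quantity bounds the ratio of diffusion to reaction at a maximum point.
If $\Theta$ is small at one time, it decreases to $0$.
The solution then varies only on the scale $\sqrt\tau$, which is much longer than the diffusive scale $\tau^{1/\alpha}$, and \eqref{eq} becomes a perturbation of an ODE.
\item[(ii)] \emph{First derivatives of the blow-up time.}
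The monotone function $\lambda\mapsto T(\lambda u_0)$ is differentiable almost everywhere.
At a point of differentiability we obtain $N\leq C\tau^{-\beta-1}$. Since $\alpha<2$, this forces $\Theta\to0$.
\item[(iii)] \emph{Convexity.}
The sets $\{T\geq\mathrm{const}\}$ are convex in the variable $\log u_0$.
Hence their boundaries have second derivatives in countably many prescribed directions at a dense set of points.
\end{itemize}

\begin{proof}[Sketch of the proof of Theorem \ref{main}]
By (i) and (ii), an open dense subset of $\mathcal B$ consists of data whose peaks all have quadratic profiles.
In this set we choose a datum with the second derivatives of (iii).
Suppose that it has two peaks, or a degenerate one.
By backward uniqueness, we can find a perturbation which lifts one peak relative to the other, or tilts the degenerate peak in a flat direction.
Such a perturbation shortens the existence time by more than the second derivatives allow.
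The blow-up set is then found by estimating the mass that $\Lambda$ carries away from the peak.
\end{proof}

\subsection{Organization of this paper}
Section \ref{sec:background} reviews earlier work.
Section \ref{sec:basic} treats the scaling and the linearized equation.
Section \ref{sec:mono} contains the monotonicity of $\Theta$ and its application to rays of data.
In Section \ref{sec:profile} we find the profiles and prove Theorem \ref{rays}, and in Section \ref{sec:set} we determine the blow-up set.
Theorem \ref{main} is proved in Section \ref{sec:proof}.

\section{Background}\label{sec:background}

\subsection{Short history of the classical case}
For $\alpha=2$ and Sobolev subcritical $p$, Giga and Kohn \cite{GK1,GK2} showed that nonnegative solutions blow up at the ODE rate and are asymptotically constant in similarity variables.
Herrero and Vel\'azquez \cite{HV} proved that in one dimension the generic behavior is single point blow-up with
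\begin{equation}\label{HVprofile}
u(x,t)\approx\kappa\Bigl(\tau+\frac{p-1}{4p}\,\frac{|x-a|^2}{|\log\tau|}\Bigr)^{-\beta}.
\end{equation}
Solutions with this profile were constructed by Bricmont and Kupiainen \cite{BK} and by Merle and Zaag \cite{MZ}, who also proved their stability.
For supercritical exponents other singularities exist.
There, Matano and Merle \cite{MM} proved the genericity of the ODE rate among radial solutions, and Wang, Wei and Wu \cite{WWW} proved a stability property of ODE blow-up without symmetry.
Theorem \ref{main} solves the genericity problem of \cite{HV} for fractional diffusion, in all dimensions and for all exponents.

\subsection{Review of the fractional case}
Sugitani \cite{Su} proved that every nonzero nonnegative solution of \eqref{eq} blows up when $p\leq1+\alpha/n$.
To our knowledge, the following two results are the closest to ours.
Ferreira and de Pablo \cite{FdP} obtained $M(t)\leq C\tau^{-\beta}$ when $p<1+\alpha/n$, and for solutions which are strictly increasing in time.
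Deng, Sire, Wei and Wu \cite{DSWW} found a monotonicity formula for $\alpha=1$.
They used it to show, for $n\leq4$ and a subcritical range of $p$, that solutions which satisfy this bound and further assumptions are asymptotically constant on the scale $|x-a|\sim\tau$.
Our results concern generic solutions only, but they hold for all $n$, $\alpha$ and $p$, and they describe the scale $\sqrt\tau$ on which the shape of the singularity appears.

\subsection{Sources of the methods}
The comparison of a solution of the linearized equation with $u^p$ goes back to Friedman and McLeod \cite{FM}.
A related device bounds a solution in terms of a slightly larger one in the work of Brezis, Cazenave, Martel and Ramiandrisoa \cite{BCMR}.
Ordered families of solutions were used to prove genericity results in \cite{MM}, by Figalli, Ros-Oton and Serra \cite{FRS} for the obstacle problem, and by Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} for mean curvature flow.
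We also use the convexity inequality of C\'ordoba and C\'ordoba \cite{CC} and the logarithmic convexity method of Agmon and Nirenberg \cite{AN}.

\section{Scaling invariance and the linearized equation}\label{sec:basic}
Let $C_b^k$ be the space of functions on $\R^n$ with bounded continuous derivatives up to order $k$. We denote the supremum norm by $\|\cdot\|$, and the ball of radius $r$ by $B_r$. For $\phi\in C_b^2$ we have
\[
\Lambda\phi(x)=c_{n,\alpha}\int_{\R^n}\frac{2\phi(x)-\phi(x+y)-\phi(x-y)}{|y|^{n+\alpha}}\,dy
\]
with $c_{n,\alpha}>0$. Splitting the integral at $|y|=r$ gives
\begin{equation}\label{split}
|\Lambda\phi(x)|\leq Cr^{2-\alpha}\sup_{B_r(x)}|\nabla^2\phi|+Cr^{-\alpha}|\phi(x)|+C\int_{|y|>r}\frac{|\phi(x+y)|}{|y|^{n+\alpha}}\,dy .
\end{equation}
The kernel $\Gamma_t$ of $P_t:=e^{-t\Lambda}$ satisfies
\begin{equation}\label{kernel}
\Gamma_t(x)\asymp\frac{t}{(t^{1/\alpha}+|x|)^{n+\alpha}},\qquad
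|\nabla^k\Gamma_t(x)|\leq\frac{C_k\,\Gamma_t(x)}{(t^{1/\alpha}+|x|)^{k}} .
\end{equation}
The first estimate is due to Blumenthal and Getoor \cite{BG}.
The second follows from it, because $\nabla\Gamma_t(x)$ is $-2\pi x$ times the kernel in dimension $n+2$ at radius $|x|$; see \cite{BJ}.

A mild solution is a solution of
\begin{equation}\label{duhamel}
u(t)=P_tu_0+\int_0^tP_{t-s}\,u(s)^p\,ds .
\end{equation}
We use the following standard consequences of Picard iteration.
A nonnegative supersolution of \eqref{duhamel} dominates $u$.
The function $T$ is lower semicontinuous, and $u(t)$ depends in a $C^1$ way on $u_0$.
If $T<\infty$, comparison with the ODE gives
\begin{equation}\label{lower}
M(t)\geq\kappa\tau^{-\beta}.
\end{equation}
The equation is invariant under
\begin{equation}\label{scaling}
u(x,t)\longmapsto\lambda^{\alpha\beta}u(\lambda x,\lambda^\alpha t),\qquad\lambda>0 .
\end{equation}
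From now on $u_0\not\equiv0$, so that $u>0$ for $t>0$.

\begin{lemma}\label{smooth}
Suppose that $0<t_0<T$ and $u\leq L$ on $\R^n\times[0,t_0]$. Then
\[
|\nabla^ku(x,t_0)|\leq C\,u(x,t_0)\qquad(x\in\R^n,\ k\geq1),
\]
where $C$ depends only on $n,\alpha,p,k,L$ and, in a locally bounded way, on $t_0$.
\end{lemma}

\begin{proof}
We may take $x=0$. Put $w:=\int(1+|y|)^{-n-\alpha}u_0\,dy\leq CL$.
Since $P_tu_0\leq u(t)\leq CP_tu_0$, estimate \eqref{kernel} and the semigroup property give, for $t_0/2\leq t\leq t_0$,
\begin{equation}\label{comparable}
u(t)\asymp w\ \text{ on }B_2,\qquad\int(1+|y|)^{-n-\alpha}u(y,t)\,dy\leq Cw .
\end{equation}
Fix an irrational $\delta\in(0,\alpha)$.
Suppose that $u/w$ is bounded in $C^{j\delta}(B_r)$ for $t\in[t',t_0]$, where $1<r\leq2$ and $t_0/2\leq t'<t_0$.
By \eqref{comparable}, the same holds for $u^p/w$.
Let $1<r'<r$ and $t'<t''<t_0$, and take $\chi\in C_c^\infty(B_r)$ equal to $1$ near $\overline B_{r'}$. For $t\in[t'',t_0]$, write
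\[
u(t)=P_{t-t'}u(t')+\int_{t'}^tP_{t-s}\bigl((1-\chi)u^p\bigr)ds+\int_{t'}^tP_{t-s}(\chi u^p)\,ds .
\]
By \eqref{kernel} and \eqref{comparable}, each derivative of the first two terms is $O(w)$ on $B_{r'}$.
The third term is $O(w)$ in $C^{(j+1)\delta}$, since $P_s$ maps $C^{j\delta}$ to $C^{(j+1)\delta}$ with norm at most $C(1+s^{-\delta/\alpha})$.
Induction on $j$ completes the proof.
\end{proof}

In particular, $u$ is a classical solution for $t>0$.
By interpolation, $u(t)$ depends continuously on $t$ and $u_0$ in every $C^k_b$.
We define the linearized operator by
\[
\LL g:=g_t+\Lambda g-pu^{p-1}g .
\]
Its potential is bounded on compact subintervals of $[0,T)$, so the comparison principle holds for bounded sub- and supersolutions.
On compact subintervals of $(0,T)$, all spatial derivatives of the potential are bounded as well.
Hence bounded solutions of $\LL g=0$ immediately belong to every $C_b^k$, and $L^2$ solutions to every $H^k$.
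For $\phi\in C_b^0$, let $g[\phi]$ be the solution of $\LL g=0$ with $g(0)=u_0\phi$.
It is the derivative at $s=0$ of the solution of \eqref{eq} with datum $u_0e^{s\phi}$.

Since $y\mapsto y^p$ is convex, we have $\Lambda(u^p)\leq pu^{p-1}\Lambda u$. Thus, for every unit vector $\omega$,
\begin{equation}\label{subsuper}
\LL u\leq0,\qquad\LL(u^p)\leq0,\qquad\LL(\partial_\omega^2u)=p(p-1)u^{p-2}(\partial_\omega u)^2\geq0 .
\end{equation}
The first two inequalities imply
\begin{equation}\label{g1lower}
g[1]\geq u,\qquad g[1]\geq\|u_0\|^{1-p}u^p .
\end{equation}

\begin{lemma}\label{amplitude}
If $0<s\leq1$ and $0<t<T(e^su_0)$, then $M(t)\leq e\kappa\|u_0\|\,s^{-\beta}$.
\end{lemma}

\begin{proof}
Let $v_\sigma$ be the solution with datum $e^\sigma u_0$, for $0\leq\sigma\leq s$.
By \eqref{g1lower}, $\partial_\sigma v_\sigma\geq(e\|u_0\|)^{1-p}v_\sigma^p$.
Integration in $\sigma$ gives $\beta u^{1-p}\geq(e\|u_0\|)^{1-p}s$.
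\end{proof}

\begin{lemma}\label{convex}
Let $\phi\in C_b^0$ and let $v$ be the solution with datum $u_0e^\phi$.
Then $T(u_0e^{\theta\phi})\geq\min\{T(u_0),T(u_0e^\phi)\}$ for $0\leq\theta\leq1$. At positive times before this minimum,
\begin{equation}\label{tangent}
v\geq u\exp(g[\phi]/u).
\end{equation}
\end{lemma}

\begin{proof}
By H\"older's inequality, $u^{1-\theta}v^\theta$ is a supersolution of \eqref{duhamel} with datum $u_0e^{\theta\phi}$.
So it dominates the corresponding solution $v_\theta$, which proves the first statement.
Moreover, $\log v_\theta-\log u\leq\theta(\log v-\log u)$. Divide by $\theta$ and let $\theta\to0$.
\end{proof}

\begin{lemma}\label{dense}
Assume that $u_0>0$, and let $\{\eta_j\}\subset C_c^\infty(\R^n)$ be dense in $L^2$.
For $0<t_1<T$ and $m\geq0$, the closure of $\{g[\eta_j](t_1)\}$ in $C_b^m$ contains $C_c^\infty(\R^n)$.
\end{lemma}

\begin{proof}
Let $S(t,t')$ be the solution operator of $\LL g=0$ on $L^2$.
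We first show that $S(t',0)$ has dense range for $0<t'<T$.
Its adjoint is the solution operator of an equation $y'+\Lambda y=Vy$ on $[0,t']$ with $V$ bounded.
Suppose that $y(0)\neq0$. As long as $y\neq0$, the quotient $q:=\langle\Lambda y,y\rangle/\|y\|_2^2$ satisfies, inside this interval,
\[
q'=\frac{-2\|(\Lambda-q)y\|_2^2+2\langle(\Lambda-q)y,Vy\rangle}{\|y\|_2^2}\leq\frac12\sup V^2 .
\]
Since $(\log\|y\|_2)'\geq-q-\sup|V|$, we get $y(t')\neq0$. So the adjoint is injective.

The set $\{u_0\eta_j\}$ is dense in $L^2$, and therefore so is $\{g[\eta_j](t')\}$.
Take $k>m+n/2$. For $\chi\in C_c^\infty$, we have $S(t_1,t')\chi\to\chi$ in $H^k$ as $t'\uparrow t_1$.
For fixed $t'<t_1$, the operator $S(t_1,t')$ is bounded from $L^2$ to $H^k\subset C_b^m$. The lemma follows.
\end{proof}

\section{Monotonicity formula}\label{sec:mono}
For $0<t<T$, we define
\[
N(t):=\sup_{x\in\R^n,\ |\omega|=1}\bigl(-\partial_\omega^2u(x,t)\bigr),\qquad
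\Theta(t):=\Bigl(\frac{N(t)}{M(t)}\Bigr)^{\alpha/2}M(t)^{1-p}.
\]
The functions $M$ and $N$ are positive and locally Lipschitz, and $\Theta$ is invariant under \eqref{scaling}.

\begin{proposition}\label{monoprop}
There is $c_0=c_0(n,\alpha)>0$ such that, for almost every $t$,
\begin{equation}\label{MN}
(1-c_0\Theta)M^p\leq M'\leq M^p,\qquad N'\leq pM^{p-1}N,
\end{equation}
and
\begin{equation}\label{mono}
\frac{d}{dt}\log\Theta\leq-\Bigl((p-1)\bigl(1-\tfrac\alpha2\bigr)-pc_0\Theta\Bigr)M^{p-1}.
\end{equation}
\end{proposition}

\begin{proof}
At a maximum point $x$ of $u(\,\cdot\,,t)$ we have
\[
0\leq2u(x)-u(x+y)-u(x-y)\leq\min\{N|y|^2,2M\}.
\]
Hence $0\leq\Lambda u(x)\leq c_0M(N/M)^{\alpha/2}=c_0\Theta M^p$.
If $M$ is differentiable at $t$, then $M'=u_t(x,t)$, which gives the bounds for $M'$.
By \eqref{subsuper} and comparison, $N(t)\leq N(t')\exp\int_{t'}^tpM^{p-1}$ for $t'<t$. This proves \eqref{MN}. Consequently,
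\[
\frac{d}{dt}\log\Theta\leq\Bigl(\frac{\alpha p}2-\bigl(\tfrac\alpha2+p-1\bigr)(1-c_0\Theta)\Bigr)M^{p-1},
\]
and \eqref{mono} follows from $\frac\alpha2+p-1\leq p$.
\end{proof}

We fix
\[
\varepsilon:=\frac{(p-1)(1-\alpha/2)}{2pc_0},
\]
and note that $c_0\varepsilon\leq1/2$.

\begin{theorem}[$\varepsilon$-regularity]\label{epsreg}
If $\Theta(t_0)\leq\varepsilon$, then $T<\infty$ and $\Theta$ is decreasing on $[t_0,T)$. On this interval,
\begin{equation}\label{epsconc}
\frac{N}{M^p}\leq e\,\frac{N(t_0)}{M(t_0)^p},\qquad
\frac\beta\tau\leq M^{p-1}\leq\min\Bigl\{\frac{2\beta}\tau,\ \frac\beta\tau+C\tau^{-\alpha/2}\Bigr\},
\end{equation}
where $C$ depends only on $n,\alpha,p$ and an upper bound for $N(t_0)/M(t_0)^p$.
In particular, $u$ is of ODE type.
\end{theorem}

\begin{proof}
Inequality \eqref{mono} reads $(\log\Theta)'\leq-pc_0(2\varepsilon-\Theta)M^{p-1}$.
So $\Theta$ stays below $\varepsilon$ and satisfies $\Theta'\leq-pc_0\varepsilon\,\Theta M^{p-1}$. Integration gives
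\[
\int_{t_0}^Tpc_0\Theta M^{p-1}dt\leq1 .
\]
By \eqref{MN}, the integrand bounds $(\log(N/M^p))'$ from above, and the first estimate follows.

Since $M'\geq M^p/2$, the time $T$ is finite.
The function $Z:=\beta M^{1-p}$ tends to $0$ at $T$, and $-1\leq Z'\leq-1+c_0\Theta$. Thus $\tau/2\leq Z\leq\tau$. Furthermore,
\[
\Theta=(N/M^p)^{\alpha/2}M^{-(p-1)(1-\alpha/2)}\leq C\tau^{1-\alpha/2},
\]
so $\tau-Z\leq C\tau^{2-\alpha/2}$. Since $M^{p-1}-\beta/\tau=\beta(\tau-Z)/(Z\tau)$, we obtain \eqref{epsconc}.
\end{proof}

\begin{definition}
Let $\mathcal F$ be the set of nonzero $u_0\in X$ such that $\Theta(t_0)<\varepsilon$ for some $t_0\in(0,T)$.
\end{definition}

The set $\mathcal F$ is open, because $u(t_0)$ depends continuously on $u_0$ in $C_b^2$.
By Theorem \ref{epsreg}, $\mathcal F\subset\mathcal B$ and $T\leq t+2\beta M(t)^{1-p}$ for $t\geq t_0$.
This inequality shows that $T$ is upper semicontinuous, and hence continuous, on $\mathcal F$.

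\begin{theorem}\label{Fdense}
Let $u_0\in X$. For almost every $\lambda>0$, if $\lambda u_0\in\mathcal B$ then $\lambda u_0\in\mathcal F$.
In particular, $\mathcal F$ is dense in $\mathcal B$.
\end{theorem}

\begin{proof}
The function $s\mapsto T(e^su_0)$ is nonincreasing, so it has a finite derivative at almost every point where it is finite.
Thus it suffices to show that $u_0\in\mathcal F$ whenever $T=T(u_0)<\infty$ and
\[
T(e^su_0)\geq T-Ls
\]
for some $L>0$ and all small $s>0$.

Let $t$ be close to $T$, put $s:=\tau/(4L)$, and let $v$ be the solution with datum $e^su_0$.
Then $T(e^{2s}u_0)>t$, so Lemma \ref{amplitude} applied to $v$ gives $v(t)\leq C\tau^{-\beta}$.
By \eqref{tangent}, $v\geq s\,g[1]$. Therefore
\[
g[1]\leq C\tau^{-\beta-1}.
\]
At time $T/2$, Lemma \ref{smooth} and \eqref{g1lower} give $\partial_\omega^2u\geq-Cg[1]$.
By \eqref{subsuper}, this inequality persists. Hence $N\leq C\tau^{-\beta-1}$, and \eqref{lower} yields $\Theta\leq C\tau^{1-\alpha/2}\to0$.
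\end{proof}

\section{On the profile}\label{sec:profile}
We write $\tau_i:=T-t_i$ and put
\[
\ell:=1+|\log\tau|,\qquad\gamma:=\tfrac18\min\{1,2-\alpha\},\qquad\text{so that}\quad\tfrac12\max\{1,\alpha\}=1-4\gamma .
\]
The next definition records what our constants depend on.

\begin{definition}
A solution is \emph{$K$-flat from $t_0$} if $\Theta(t_0)<\varepsilon$, $\tau_0\leq1$, and
\[
|\nabla^ku(\,\cdot\,,t_0)|\leq K\tau_0^{-k/2}u(\,\cdot\,,t_0)\qquad(1\leq k\leq4).
\]
\end{definition}

By Lemma \ref{smooth}, each point of $\mathcal F$ has a neighborhood in which all solutions are $K$-flat from $t_0$, with the same $K$ and $t_0$.
In this section $u$ is $K$-flat from $t_0$ and $t\geq t_0$. Constants depend only on $n,\alpha,p,K$ unless we say otherwise.
Since $N(t_0)\leq KM(t_0)/\tau_0\leq KM(t_0)^p/\beta$, Theorem \ref{epsreg} gives
\begin{equation}\label{flatbounds}
N\leq\frac{CM}\tau,\qquad M^{p-1}\leq\frac\beta\tau+C\tau^{-1+4\gamma}.
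\end{equation}

\begin{lemma}
Let $t_0\leq t_1\leq t<T$, and let $g$ be a $C^1$ function from $[t_1,t]$ to $C_b^2$. Then
\begin{align}
\tau\Bigl\|\frac gu(t)\Bigr\|&\leq C\tau_1\Bigl\|\frac gu(t_1)\Bigr\|+C\int_{t_1}^t(T-s)\Bigl\|\frac{\LL g}u(s)\Bigr\|ds,\label{relative}\\
\tau^{\beta+1}\|g(t)\|&\leq C\tau_1^{\beta+1}\|g(t_1)\|+C\int_{t_1}^t(T-s)^{\beta+1}\|\LL g(s)\|\,ds.\label{absolute}
\end{align}
\end{lemma}

\begin{proof}
For a nonnegative function $B$ of $t$ alone,
\[
\LL(Bu)\geq\bigl(B'-(p-1)M^{p-1}B\bigr)u,\qquad\LL B\geq B'-pM^{p-1}B .
\]
Compare $\pm g$ with such barriers, and use \eqref{flatbounds} together with $(p-1)\beta=1$ and $p\beta=\beta+1$.
\end{proof}

\begin{proposition}
For $k\geq1$ and $q\in\R$,
\begin{equation}\label{derivs}
|\nabla^k(u^q)|\leq C\tau^{-k/2}\ell^{k-1}u^q .
\end{equation}
Here $C$ depends also on $k$ and $q$, and for $k\geq5$ it may depend on $u$. Moreover,
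\begin{equation}\label{Lu}
|\nabla^k\Lambda u|\leq C\tau^{-\beta-1-k/2+3\gamma}\qquad(0\leq k\leq2).
\end{equation}
\end{proposition}

\begin{proof}
By the chain rule, it is enough to prove \eqref{derivs} for $q=1$.
From $M\geq u(x+y)\geq u(x)+\nabla u(x)\cdot y-\frac N2|y|^2$ we get $|\nabla u|^2\leq2NM\leq CM^2/\tau$.
Where $(p-1)u^{p-1}\geq1/(4\tau)$, we have $u\geq M/C$, and so $|\nabla u|\leq C\tau^{-1/2}u$.
Thus $g:=\partial_\omega u$ satisfies, at every point,
\[
g_t+\Lambda g-u^{p-1}g=(p-1)u^{p-1}g\leq\frac{|g|}{4\tau}+C\tau^{-3/2}u .
\]
For a large constant $B$, the function $B\tau^{-1/2}u$ satisfies the opposite inequality and dominates $g$ at $t_0$. This proves the case $k=1$.

For $k\geq2$, the function $\LL(\nabla^ku)$ is a linear combination of terms $u^{p-i}\nabla^{k_1}u\cdots\nabla^{k_i}u$ with $i\geq2$, all $k_j\geq1$ and $\sum k_j=k$.
By induction, it is bounded by $C\tau^{-1-k/2}\ell^{k-2}u$. Then \eqref{relative} gives \eqref{derivs}.
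Finally, \eqref{Lu} follows from \eqref{derivs} and \eqref{split} with $r=\sqrt\tau$.
\end{proof}

We now regard \eqref{eq} as an ODE at each point. Put $Y:=\tau^\beta u/\kappa$. By \eqref{Lu} and \eqref{flatbounds},
\begin{equation}\label{Yeq}
|\tau Y_t-\beta(Y^p-Y)|\leq C_1\tau^\gamma,\qquad1\leq\max_xY\leq1+C\tau^\gamma .
\end{equation}
Choose $c_1>0$ with $\beta(y-y^p)\geq c_1y(1-y)$ on $[0,1]$, and put $A:=4C_1/c_1$.
Let $t_*$ be the first time in $[t_0,T)$ at which $A\tau^\gamma\leq1/2$.

\begin{lemma}\label{decay}
Let $t_1\geq t_*$ and $A\tau_1^\gamma\leq\delta\leq1/2$, and put $\mu:=\min\{\gamma,c_1\delta/2\}$.
If $Y(x,t_1)\leq1-\delta$, then $Y(x,t)\leq(1-\delta)(\tau/\tau_1)^\mu$ for $t\geq t_1$.
\end{lemma}

\begin{proof}
Denote the right-hand side by $\bar Y$. Since $\bar Y\geq\frac12(\tau/\tau_1)^\gamma$, we have $C_1\tau^\gamma\leq\frac12c_1\delta\bar Y$. Therefore
\[
\beta(\bar Y^p-\bar Y)+C_1\tau^\gamma\leq-\tfrac12c_1\delta\bar Y\leq\tau\bar Y_t ,
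\]
and the lemma follows from \eqref{Yeq} by comparison of ODEs.
\end{proof}

\begin{proposition}\label{peaks}
The peaks form the nonempty compact set $\bigcap_{t\geq t_*}E_t$, where
\[
E_t:=\{\,x\mid Y(x,t)\geq1-A\tau^\gamma\,\}.
\]
On every closed set without peaks, $Y\to0$ uniformly as $t\to T$.
\end{proposition}

\begin{proof}
Each $E_t$ is nonempty and compact.
By Lemma \ref{decay} with $\delta=A\tau_1^\gamma$, a point outside $E_{t_1}$ lies outside every later $E_t$, and $Y\to0$ uniformly outside $E_{t_1}$.
So the sets $E_t$ decrease, and by \eqref{Yeq} their intersection is the set of peaks.
A closed set which misses the intersection misses some $E_{t_1}$.
\end{proof}

Let $a$ be a peak and $R\geq1$. Since $Y(a,t)\geq1/2$, estimate \eqref{derivs} with $k=1$ gives
\begin{equation}\label{core}
u(x,t)\geq c_R\,\tau^{-\beta}\qquad\text{for }t\geq t_*,\ |x-a|\leq R\sqrt\tau .
\end{equation}
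Put $z:=\beta u^{1-p}$, so that $u=\kappa z^{-\beta}$.

\begin{theorem}\label{quadratic}
Every peak $a$ has a quadratic profile $Q_a$, and $\nabla^2z(a,t)\to2Q_a$.
For $t_*\leq t_1\leq t$ and $|x-a|\leq R\sqrt\tau$,
\begin{equation}\label{zest}
|\nabla z(a,t)|\leq C\tau^{1/2+\gamma},\qquad|\nabla^2z(x,t)-\nabla^2z(x,t_1)|\leq C_R\,\tau_1^\gamma .
\end{equation}
\end{theorem}

\begin{proof}
We have $z_t=-1+u^{-p}\Lambda u$. In the region \eqref{core}, estimates \eqref{derivs} and \eqref{Lu} give
\[
|\nabla^kz_t|\leq C_R\,\tau^{-k/2+\gamma}\qquad(k=1,2).
\]
If $(x,t)$ is in this region, so is $(x,s)$ for $t_1\leq s\leq t$. Integration over $[t_1,t]$ gives the second estimate.
By \eqref{derivs}, $|\nabla z(a,t)|\leq C\sqrt\tau\to0$, so integration over $[t,T)$ gives the first.

The second estimate shows that $\nabla^2z(a,t)$ has a limit, which we call $2Q_a$.
Letting first $t\to T$ and then $t_1\to T$ in it, we see that $\nabla^2z(\,\cdot\,,t)\to2Q_a$ uniformly on $B_{R\sqrt\tau}(a)$.
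Since $z(a,t)/\tau\to1$, Taylor's formula gives
\[
z(a+\sqrt\tau\,\xi,t)/\tau\to1+Q_a(\xi)
\]
uniformly for $|\xi|\leq R$. Finally, $Q_a\geq0$ because $\min_xz/\tau\to1$.
\end{proof}

Theorem \ref{rays} follows from Theorems \ref{epsreg}, \ref{Fdense} and \ref{quadratic} and Proposition \ref{peaks}.

\begin{definition}
Let $\mathcal G$ be the set of $u_0\in\mathcal F$ whose solution has exactly one peak $a$, with $Q_a$ positive definite.
\end{definition}

\begin{proposition}\label{open}
Let $u_0^j\to u_0$ in $\mathcal F$, and let $a_j$ be a peak of the solution $u^j$, with profile $Q_j$.
Then a subsequence of $(a_j,Q_j)$ converges to $(a,Q_a)$ for some peak $a$ of $u$.
Moreover, $\mathcal G$ is open, and $(T,a,Q_a)$ is continuous on $\mathcal G$.
\end{proposition}

\begin{proof}
We may assume that all solutions are $K$-flat from $t_0$.
We have $T_j\to T$, and $u^j(t)\to u(t)$ in $C_b^2$ for each $t\in(0,T)$.
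By Proposition \ref{peaks} applied to $u^j$, the sequence $a_j$ is bounded, and its limit points lie in $E_t$ for all $t$ close to $T$.
So we may assume that $a_j$ converges to a peak $a$.
Apply \eqref{zest} to $u^j$, and let first $j\to\infty$ and then $t_1\to T$.
This gives $Q_j\to Q_a$. It also gives
\begin{equation}\label{hessconv}
\sup_{|x-a_j|\leq r_j}|\nabla^2z^j(x,T_j-r_j^2)-2Q_a|\to0
\end{equation}
for every sequence of positive numbers $r_j\to0$.

Now let $u_0\in\mathcal G$. It remains to exclude that infinitely many $u^j$ have a second peak $a_j'$.
Both peaks would converge to $a$, so $r_j:=|a_j-a_j'|\to0$.
By \eqref{hessconv} and $Q_a>0$, the gradients of $z^j(\,\cdot\,,T_j-r_j^2)$ at $a_j$ and $a_j'$ differ by at least $cr_j$ for some $c>0$.
By \eqref{zest}, both are $O(r_j^{1+2\gamma})$. This is a contradiction.
\end{proof}

\section{The blow-up set}\label{sec:set}
The condition $p\leq\frac{n+4}{n+2}$ is equivalent to $\beta\geq\frac n2+1$. In this section constants may depend on $u$.

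\begin{proposition}\label{global}
If $\beta\geq\frac n2+1$ and $u_0\in\mathcal F$, then $u(x,t)\to\infty$ for every $x$.
\end{proposition}

\begin{proof}
Fix $x$ and a peak $a$. By \eqref{kernel}, $\Gamma_s(x-y)\geq cs$ for $0<s\leq1$ and $|y-a|\leq1$. So \eqref{duhamel} and \eqref{core} give
\[
u(x,t)\geq c\int_{t_*}^t(t-s)(T-s)^{n/2-\beta-1}ds .
\]
As $t\to T$, the integral increases to $\int_{t_*}^T(T-s)^{n/2-\beta}ds=\infty$.
\end{proof}

Here and in the next section we use the weight
\[
\rho(x,t):=\min\{1,\sqrt\tau+|x|\}.
\]

\begin{proposition}\label{single}
Let $\beta<\frac n2+1$ and $u_0\in\mathcal G$, and suppose that the peak is the origin.
Then $u\leq C\rho^{-2\beta}$, and \eqref{fullprofile} holds.
\end{proposition}

\begin{proof}
By \eqref{profile} and $Q>0$, there are $\delta\in(0,1/2]$ and a small $r_0>0$ such that $Ar_0^{2\gamma}\leq\delta$ and $Y(x,T-|x|^2)\leq1-\delta$ for $0<|x|<r_0$.
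For these $x$, put $t_x:=T-|x|^2$.
For $|x|\geq r_0$, Proposition \ref{peaks} provides a time $t_x\geq T-r_0^2$, independent of $x$, with $Y(x,t_x)\leq1-\delta$.

For $t\leq t_x$, the bound $u\leq C\rho^{-2\beta}$ follows from $M\leq C\tau^{-\beta}$.
For $t\geq t_x$, we have $|x|\geq\sqrt\tau$ and $\rho\asymp\min\{1,|x|\}$.
Lemma \ref{decay} gives $\int_{t_x}^Tu(x,t)^{p-1}dt\leq C$. Hence, by Gronwall's inequality,
\begin{equation}\label{gronwall}
u(x,t)\leq C\rho^{-2\beta}+C\int_{t_x}^t|\Lambda u(x,s)|\,ds\qquad(t\geq t_x).
\end{equation}

Choose $\nu$ with $\max\{\frac\alpha2,\beta-\frac n2\}<\nu<1$. Suppose that, for some $q\geq0$,
\begin{equation}\label{induct}
u\leq C(\rho^{-2\beta}+\tau^{-q})\qquad\text{on }\R^n\times[t_*,T).
\end{equation}
This is true for $q=\beta$. We claim that \eqref{induct} implies
\begin{equation}\label{Lufar}
|\Lambda u|\leq C\tau^{-\nu}(\rho^{-2\beta}+\tau^{-q})\qquad\text{for }|x|\geq\sqrt\tau .
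\end{equation}
Use \eqref{split} with $r=\sqrt\tau$. By \eqref{derivs}, the first two terms are at most $C\ell\tau^{-\alpha/2}u(x,t)$.
In the integral, the term $\tau^{-q}$ of \eqref{induct} contributes at most $C\tau^{-\alpha/2-q}$.
The term $\rho^{-2\beta}$ contributes at most $C\tau^{-\alpha/2}\rho(x)^{-2\beta}$ on $\{|x+y|\geq|x|/2\}$.
On the remaining set, its contribution is at most
\[
\frac C{|x|^{n+\alpha}}\int_{B_{|x|/2}}\rho^{-2\beta}
\leq\frac{C\tau^{-\nu}}{|x|^{n+\alpha}}\int_{B_{|x|/2}}\rho^{2\nu-2\beta}
\leq\frac{C\tau^{-\nu}}{|x|^{\alpha}}\rho(x)^{2\nu-2\beta}
\leq C\tau^{-\nu}\rho(x)^{-2\beta}.
\]
Here we used in turn $\rho\geq\sqrt\tau$, $2\nu-2\beta>-n$ and $2\nu>\alpha$. This proves \eqref{Lufar}.

By \eqref{gronwall} and \eqref{Lufar}, estimate \eqref{induct} holds with $q$ replaced by $\max\{0,q-\frac{1-\nu}2\}$.
After finitely many steps $q=0$. Thus $u\leq C\rho^{-2\beta}$, and $|\Lambda u|\leq C\tau^{-\nu}\rho^{-2\beta}$ for $|x|\geq\sqrt\tau$.

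In the region $|x|\leq\sqrt\tau$, formula \eqref{fullprofile} is \eqref{profile}.
For small $x$ and $t\geq t_x$, compare $u$ with $\bar u:=\kappa(\tau+Q(x))^{-\beta}$, which solves $\bar u_t=\bar u^p$.
The interval $[t_x,T)$ has length $|x|^2$, and on it $u\leq C|x|^{-2\beta}$ and $\bar u\asymp|x|^{-2\beta}$. So Gronwall's inequality gives
\[
|u-\bar u|(x,t)\leq C|u-\bar u|(x,t_x)+C|x|^{-2\beta+2(1-\nu)}.
\]
By \eqref{profile}, the right-hand side is $o(|x|^{-2\beta})$ as $x\to0$.
\end{proof}

\section{Genericity theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{epsreg} and \ref{Fdense} and Propositions \ref{open}, \ref{global} and \ref{single}, it remains to prove that $\mathcal G$ is dense in $\mathcal F$.
Since $\mathcal F$ is open, it suffices to approximate a strictly positive $\bar u_0\in\mathcal F$.
Fix a sequence $\{\eta_j\}\subset C_c^\infty(\R^n)$ which is dense in $L^2$.

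\begin{claim}\label{claim1}
Arbitrarily close to $\bar u_0$, there is a positive $u_0\in\mathcal F$ with the following property.
For each $j$, there are numbers $b_j$ and $C_j$ such that, for $t$ close to $T$,
\begin{equation}\label{second}
\bigl|g[\eta_j+b_j]\bigr|\leq C_j\sqrt\tau\,u^p\qquad\text{wherever }Y\geq1/2 .
\end{equation}
\end{claim}

\begin{proof}
Put $\bar T:=T(\bar u_0)$. For $\phi\in C_b^0$, define
\[
\Psi(\phi):=\sup\{\,s\in\R\mid T(\bar u_0e^{\phi+s})\geq\bar T\,\}.
\]
Lemma \ref{amplitude} shows that $T(e^s\bar u_0)<\bar T$ for $s>0$, so $\Psi(0)=0$.
By comparison $\Psi$ is $1$-Lipschitz, and by Lemma \ref{convex} it is concave.

Choose $\delta_j>0$ with $\sum\delta_j\|\eta_j\|$ small. Let $\phi=\sum\theta_j\delta_j\eta_j$, where the $\theta_j$ are independent and uniformly distributed in $[-1,1]$.
A concave function of one variable has a second order expansion at almost every point.
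By Fubini's theorem, we can therefore fix a value of $\phi$ such that, for each $j$, there are $b_j$ and $L_j>0$ with
\begin{equation}\label{alex}
\Psi(\phi+s\eta_j)>\Psi(\phi)+b_js-L_js^2\qquad\text{for all small }s\neq0 .
\end{equation}
Put $u_0:=\bar u_0e^{\phi+\Psi(\phi)}$. It is close to $\bar u_0$, so it lies in $\mathcal F$.
Since $T$ is continuous on $\mathcal F$, we have $T(u_0)=\bar T$. Fix $K$ and $t_0$ such that all solutions with data near $u_0$ are $K$-flat from $t_0$.

Let $v_s$ be the solution with datum $u_0\exp(s(\eta_j+b_j)-L_js^2)$, for small $s\neq0$.
By \eqref{alex}, it exists on $[0,T)$. By \eqref{epsconc}, $v_s\leq2^\beta\kappa\tau^{-\beta}$ for $t\geq t_0$. So \eqref{tangent} gives
\[
s\,\frac{g[\eta_j+b_j]}u-L_js^2\,\frac{g[1]}u\leq\log\frac{2^\beta}Y .
\]
At time $t_0$ we have $g[1]\leq CP_{t_0}u_0\leq Cu$, so $g[1]\leq Cu/\tau$ by \eqref{relative}.
Taking $s=\pm\sqrt\tau$, we find that $\sqrt\tau\,|g[\eta_j+b_j]|/u$ is bounded on $\{Y\geq1/2\}$ for $t$ close to $T$.
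Since $u^{p-1}\asymp1/\tau$ there, this is \eqref{second}.
\end{proof}

We show that this $u_0$ belongs to $\mathcal G$. After a translation, the origin is a peak.
Fix $\psi\in C_c^\infty(\R^n)$ with $\psi(0)=0$, and an integer $m>3/(2\gamma)$.
Given $t_1\in[t_*,T)$, Lemma \ref{dense} provides an index $j$ with
\begin{equation}\label{approx}
\bigl\|g[\eta_j](t_1)-u(t_1)^p\psi\bigr\|_{C_b^m}\leq\tau_1^{-\beta}.
\end{equation}
We put
\[
b:=b_j,\qquad g:=g[\eta_j]+b\,g[1],\qquad h:=\tau^{\beta+1}g,\qquad\zeta:=g/u^p .
\]
From now on $t\geq t_1$. The constants $C$ and $C_R$ may depend on $u$ and $\psi$, but \emph{not on $t_1$ or $j$}.

First we show that
\begin{equation}\label{hderivs}
|\nabla^kh|\leq C\tau^{-k/2}\ell^k\qquad(0\leq k\leq m).
\end{equation}
By \eqref{approx} and \eqref{derivs}, these bounds hold for $\tau^{\beta+1}g[\eta_j]$ at time $t_1$. They also hold for $\tau^{\beta+1}g[1]$ at time $t_0$.
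For a solution $\tilde g$ of $\LL\tilde g=0$, they propagate by induction on $k$.
Indeed, the bounds of lower order and \eqref{derivs} give $|\LL(\nabla^k\tilde g)|\leq C\tau^{-\beta-2-k/2}\ell^{k-1}$ for $k\geq1$, and we apply \eqref{absolute}.
By \eqref{second}, $\zeta(0,t)\to0$. Since $g[1]\geq cu^p$ by \eqref{g1lower}, it follows that $|b|\leq C$, and \eqref{hderivs} is proved.

For $0\leq\sigma<1$, consider the estimate
\begin{equation}\label{Ssigma}
|h|\leq C\rho^\sigma\qquad\text{on }\R^n\times[t_1,T).
\end{equation}
By \eqref{hderivs}, it holds for $\sigma=0$.

\begin{claim}\label{claim2}
If \eqref{Ssigma} holds, then for $k=0,1$,
\begin{align}
|\nabla^k\Lambda h|&\leq C\rho^\sigma\tau^{-k/2-1+2\gamma}&&\text{on }\R^n,\label{Lh}\\
|\nabla^k\zeta_t|&\leq C_R\,\tau^{(\sigma-k)/2-1+\gamma}&&\text{on }B_{R\sqrt\tau}.\label{zetat}
\end{align}
Moreover,
\begin{gather}
|\zeta(0,t)|\leq C\tau^{\sigma/2+\gamma},\qquad|b|\leq C\tau_1^{\sigma/2+\gamma},\label{zeta0}\\
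|\nabla\zeta(\,\cdot\,,t_1)-\nabla\psi|\leq C\tau_1^{(\sigma-1)/2+3\gamma/4}\qquad\text{on }B_{\sqrt{\tau_1}}.\label{zeta1}
\end{gather}
\end{claim}

\begin{proof}
On $B_{\sqrt\tau}(x)$, the weight $\rho$ is comparable to $\rho(x)$.
Interpolation on this ball between \eqref{Ssigma} and \eqref{hderivs} gives, for $k\leq3$,
\begin{equation}\label{interp}
\tau^{k/2}|\nabla^kh|\leq C\rho^{\sigma(1-k/m)}\ell^k\leq C\rho^\sigma\tau^{-\gamma},
\end{equation}
by $\rho\geq\sqrt\tau$ and the choice of $m$.
We also have $\rho(x+y)^\sigma\leq\rho(x)^\sigma+\min\{1,|y|\}^\sigma$ and
\[
\int_{|y|>\sqrt\tau}\frac{\min\{1,|y|\}^\sigma}{|y|^{n+\alpha}}\,dy\leq C\ell\,\tau^{\sigma/2-\max\{\sigma,\alpha\}/2}\leq C\rho^\sigma\tau^{-1+3\gamma}.
\]
So \eqref{split}, applied to $\nabla^kh$ with $r=\sqrt\tau$, gives \eqref{Lh}. The equations for $u$ and $g$ yield
\[
\zeta_t=-u^{-p}\Lambda g+p\,g\,u^{-p-1}\Lambda u .
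\]
Hence \eqref{zetat} follows from \eqref{Lh}, \eqref{interp}, \eqref{derivs}, \eqref{Lu} and \eqref{core}.

Since $\zeta(0,t)\to0$, integration of \eqref{zetat} over $[t,T)$ gives the first part of \eqref{zeta0}.
By \eqref{approx}, on $B_{\sqrt{\tau_1}}$ we can write
\begin{equation}\label{zetainit}
\zeta(\,\cdot\,,t_1)=\psi+b\,\frac{g[1]}{u^p}+f,\qquad|f|\leq C\tau_1,\quad|\nabla f|\leq C\sqrt{\tau_1}.
\end{equation}
Evaluating at the origin, where $\psi=0$ and $g[1]/u^p\geq c$, we get the bound for $b$.
Finally, $|\nabla(g[1]/u^p)|\leq C\tau^{-1/2}\ell$ on $B_{\sqrt\tau}$, so differentiation of \eqref{zetainit} gives \eqref{zeta1}.
\end{proof}

\begin{claim}
The origin is the only peak.
\end{claim}

\begin{proof}
Suppose that $a\neq0$ is another peak, and choose $\psi$ with $\psi(a)=1$.
For $\sigma=0$, the proof of \eqref{zetat} applies at $a$ as well.
Since $\zeta(a,t)\to0$ by \eqref{second}, we get $|\zeta(a,t_1)|\leq C\tau_1^\gamma$.
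On the other hand, \eqref{approx} and \eqref{zeta0} give
\[
|\zeta(a,t_1)-1|\leq C\tau_1+C|b|\leq C\tau_1^\gamma .
\]
This is impossible for $t_1$ close to $T$.
\end{proof}

\begin{claim}\label{claim4}
If \eqref{Ssigma} holds for $\sigma$, and $\sigma':=\sigma+\gamma<1$, then it holds for $\sigma'$.
\end{claim}

\begin{proof}
First let $|x|\leq\sqrt\tau$. By \eqref{zetat}, $|\nabla\zeta_t|\leq C\tau^{(\sigma'-1)/2-1}$ in this region.
Integrating from $t_1$ and using \eqref{zeta1}, we get $|\nabla\zeta(x,t)|\leq C\tau^{(\sigma'-1)/2}$.
Together with \eqref{zeta0}, this gives
\[
|h|\leq C|\zeta|\leq C\tau^{\sigma'/2}\qquad\text{for }|x|\leq\sqrt\tau .
\]

Next let $|x|>\sqrt\tau$. Put $d:=\min\{1,|x|\}$ and $t':=\max\{t_1,T-|x|^2\}$. Then $|h(x,t')|\leq Cd^{\sigma'}$.
If $t'>t_1$, this is the previous estimate.
If $t'=t_1$, it follows from $|h(x,t_1)|\leq C|\psi(x)|+\tau_1+C|b|$, from \eqref{zeta0}, and from $\tau_1\leq d^2$. Now
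\[
h_t=\Bigl(pu^{p-1}-\frac{\beta+1}\tau\Bigr)h-\Lambda h,
\]
and by \eqref{flatbounds} the coefficient of $h$ is at most $C\tau^{-1+4\gamma}$, which is integrable.
On $[t',T)$ we have $\tau\leq d^2$ and $\rho\leq2d$. Thus \eqref{Lh} gives
\[
|h(x,t)|\leq Cd^{\sigma'}+Cd^{\sigma+4\gamma}\leq C\rho^{\sigma'}.\qedhere
\]
\end{proof}

After finitely many applications of Claim \ref{claim4}, estimate \eqref{Ssigma} holds for some $\sigma\in[1-\gamma,1)$. Then Claim \ref{claim2} gives
\begin{gather*}
|\nabla\zeta_t|\leq C_R\,\tau^{-1+\gamma/2}\ \text{ on }B_{R\sqrt\tau},\qquad|\zeta(0,t)|\leq C\tau^{1/2+\gamma/2},\\
|\nabla\zeta(0,t_1)-\nabla\psi(0)|\leq C\tau_1^{\gamma/4}.
\end{gather*}
So $\nabla\zeta(0,t)$ converges to a vector $W$ with
\begin{equation}\label{W}
|W-\nabla\psi(0)|\leq C\tau_1^{\gamma/4}.
\end{equation}
For $t_1\leq t_2\leq t$ and $|x|\leq R\sqrt\tau$, we have $|\nabla\zeta(x,t)-\nabla\zeta(x,t_2)|\leq C_R\tau_2^{\gamma/2}$.
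Letting first $t\to T$ and then $t_2\to T$, we see that $\nabla\zeta\to W$ uniformly on $B_{R\sqrt\tau}$, for every $R$. Hence
\begin{equation}\label{linear}
\zeta(\sqrt\tau\,\xi,t)/\sqrt\tau\to W\cdot\xi\qquad\text{for every }\xi\in\R^n .
\end{equation}

Suppose that the profile $Q$ at the origin vanishes on a unit vector $\omega$.
Choose $\psi$ with $\nabla\psi(0)=\omega$. By \eqref{W}, we can fix $t_1$, and with it $j$, so that $W\cdot\omega\geq1/2$.
For every $R>0$, formula \eqref{profile} gives $Y(R\sqrt\tau\,\omega,t)\to1$.
So \eqref{second} and \eqref{linear} imply $R/2\leq C_j$ for every $R$, which is absurd.
Therefore $Q$ is positive definite and $u_0\in\mathcal G$.
\end{proof}

We end by showing that, unlike \eqref{HVprofile}, the generic profile need not be radially symmetric.

\begin{corollary}\label{allQ}
The profiles of the data in $\mathcal G$ are dense in the set of positive definite quadratic forms.
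\end{corollary}

\begin{proof}
Let $\bar Q$ be positive definite and put $u_0:=\kappa(\delta+\bar Q)^{-\beta}$ with $\delta>0$ small.
Then $|\nabla^ku_0|\leq K'\delta^{-k/2}u_0$ for $1\leq k\leq4$, with $K'$ independent of $\delta$.
On a short time interval, depending on $\delta$, the Picard iterates $v_i$ of \eqref{duhamel} lie between $P_tu_0$ and $2P_tu_0$.
If $|\nabla^kv_i|\leq2K'\delta^{-k/2}v_i$ for $1\leq k\leq4$, then
\[
|\nabla^kv_{i+1}|\leq(K'\delta^{-k/2}+C_\delta t)P_tu_0 .
\]
By induction, $|\nabla^ku|\leq2K'\delta^{-k/2}u$ for small times.
So for all small $t_0>0$ we have $\Theta(t_0)\leq C\delta^{1-\alpha/2}<\varepsilon$, and $\tau_0\leq3\delta$ by \eqref{epsconc}.
Thus $u$ is $K$-flat from $t_0$ with $K$ independent of $\delta$, and $t_*=t_0$ if $\delta$ is small.

By \eqref{zest}, every peak $a$ satisfies $|2Q_a-\nabla^2z(a,t_0)|\leq C\delta^\gamma$.
Letting $t_0\to0$, we get $|Q_a-\bar Q|\leq C\delta^\gamma$.
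Now approximate $u_0$ by elements of $\mathcal G$ and apply Proposition \ref{open}.
\end{proof}

\end{document}
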